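\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\sparse}{\mathrm{sp}}

\begin{document}

\title[Trains of wave packets]{The lack of compactness in the endpoint Strichartz inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Profile decompositions fail in the endpoint Strichartz norms $L^2_tL^r_x$. We prove a substitute: a Schr\"odinger wave has a large Keel--Tao norm if and only if its datum correlates with a train of Gaussians whose lifespans form a sparse family of intervals. This gives a decomposition into trains, with a remainder which is small at the endpoint, and the inverse Strichartz inequality with optimal exponent near the endpoint. Versions are given for the wave and Dirac equations and for general matrix-valued propagators.
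\end{abstract}

\maketitle

\section{Introduction}

A critical inequality is never compact, and many of its applications depend on knowing exactly why. For the Sobolev embedding, G\'erard \cite{G} showed that translations and dilations are the only obstructions. The corresponding results for the Sobolev--Strichartz inequalities are due to Bahouri and G\'erard \cite{BG} for the wave equation, to Keraani \cite{K} for the Schr\"odinger equation, and to Fanelli and Visciglia \cite{FV} for abstract homogeneous propagators. At the lowest regularity, Galilean or Lorentz transformations also enter; see Bourgain \cite{Bo} and Ramos \cite{R}.

We recall the statement for the Schr\"odinger equation. Throughout, $d\geq3$ and $L^p_tL^q_x:=L^p(\R;L^q(\R^d))$. A pair $(p,q)$ is admissible if $p\ge2$ and $\frac2p+\frac dq=\frac d2$.

\begin{thm}[B\'egout--Vargas \cite{BV}, after \cite{MV,CK}]\label{thm:old}
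Let $(f_n)$ be bounded in $L^2(\R^d)$. Along a subsequence, there are compositions $g_n^j$ of space-time translations, dilations and modulations such that $(g^j_n)^{-1}f_n\rightharpoonup U^j$ and
\[
f_n=\sum_{j=1}^Jg_n^jU^j+R_n^J,\qquad
\lim_{J\to\infty}\limsup_{n\to\infty}\|e^{it\Delta}R_n^J\|_{L^p_tL^q_x}=0,
\]
for every admissible pair with $2<p<\infty$.
\end{thm}

None of these results covers the time exponent $p=2$. In particular, they do not describe the endpoint inequality of Keel and Tao \cite{KT},
\begin{equation}\label{eq:KT}
\|e^{it\Delta}f\|_{L^2_tL^r_x}\leq C\|f\|_{L^2},\qquad r=\frac{2d}{d-2},
\end{equation}
from which all the other admissible estimates follow. The same exponent is excluded from Shao's theorem on maximizers \cite{Sh} (see also \cite{GNO}) and from the recent Besov refinement of Hadama and Toyoshima \cite{HT}. In fact, Theorem \ref{thm:old} is false for $p=2$, because many small bubbles living at different times contribute as much as a single large one (Remark \ref{rem:fail}). Our purpose is to show that this is the only new phenomenon, and to identify the arrangements of bubbles which produce it.

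Let $\D_k$ be the set of dyadic intervals of length $2^k$, let $\D=\bigcup_{k\in\Z}\D_k$, and let $t_I$ be the left endpoint of $I$. A family $\mathcal S\subset\D$ is \emph{sparse} if there are pairwise disjoint sets $G_I\subset I$, $I\in\mathcal S$, with $|G_I|\geq|I|/2$. For nonnegative numbers $a=(a_I)_{I\in\D}$, put
\[
\|a\|_{\sparse}:=\sup_{\mathcal S\text{ sparse}}\Big(\sum_{I\in\mathcal S}a_I^2\Big)^{1/2}.
\]
The \emph{packets with lifespan $I$}, and the correlation of $f$ with them, are
\[
\varphi_{I,y,\xi}:=e^{-it_I\Delta}\Big[(\pi|I|)^{-\frac d4}e^{i\xi\cdot x}e^{-\frac{|x-y|^2}{2|I|}}\Big],
\qquad
\gamma_I(f):=\sup_{y,\xi\in\R^d}|\langle f,\varphi_{I,y,\xi}\rangle|.
\]
A \emph{train} is a sum $\sum_{I\in\mathcal S}c_I\varphi_I$, where $\mathcal S$ is a finite sparse family of arbitrary cardinality and $\varphi_I$ is a packet with lifespan $I$. Here is the main result.

\begin{thm}\label{thm:main}
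There exist $\theta\in(0,1)$, $p_0>2$ and $C>0$, depending only on $d$, such that the following holds for every $f\in L^2(\R^d)$, with $r=2d/(d-2)$.
\begin{itemize}
\item[(i)] We have
\begin{equation}\label{eq:two}
C^{-1}\|\gamma(f)\|_{\sparse}\leq\|e^{it\Delta}f\|_{L^2_tL^r_x}\leq C\|\gamma(f)\|_{\sparse}^\theta\|f\|_{L^2}^{1-\theta}.
\end{equation}
\item[(ii)] For every $J\geq1$ there are trains $W^j=\sum_Ic^j_I\varphi^j_I$ such that
\begin{gather}
f=\sum_{j=1}^JW^j+R^J,\qquad \|e^{it\Delta}R^J\|_{L^2_tL^r_x}\leq CJ^{-\theta/2}\|f\|_{L^2},\\
C^{-1}\sum_{j,I}|c_I^j|^2+\|R^J\|_{L^2}^2\leq\|f\|_{L^2}^2.
\end{gather}
\item[(iii)] For every admissible pair with $2<p\leq p_0$,
\begin{equation}\label{eq:sharp}
\|e^{it\Delta}f\|_{L^p_tL^q_x}\leq C\Big(\sup_I\gamma_I(f)\Big)^{1-\frac2p}\|f\|_{L^2}^{\frac2p}.
\end{equation}
The exponent $1-\frac2p$ cannot be increased.
\end{itemize}
\end{thm}

\begin{remark}\label{rem:fail}
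Let $\varphi=\varphi_{[0,1),0,0}$ and $f_n=n^{-1/2}\sum_{j=1}^ne^{-ijT\Delta}\varphi$, where $T=T(n)$ is very large. A Gaussian computation gives
\[
\gamma_I(e^{-i\tau\Delta}\varphi)\lesssim\Big(\frac{|I|^{1/2}}{1+|I|+|\tau-t_I|}\Big)^{d/2}.
\]
For each $I$, this is $O(T^{-d/4})$ for all but one of the values $\tau=jT$. Hence $\|f_n\|_{L^2}\sim1$ and $\sup_I\gamma_I(f_n)\lesssim n^{-1/2}$. On $[jT,jT+1]$ the $j$-th term dominates, so
\[
\|e^{it\Delta}f_n\|_{L^p_tL^q_x}\gtrsim n^{\frac1p-\frac12},\qquad 2\le p<\infty.
\]
This proves the optimality in (iii). Moreover, all the profiles of $(f_n)$ vanish, by \eqref{eq:gabor} below, while its endpoint norm does not tend to zero. Thus no decomposition into boundedly many bubbles is possible for \eqref{eq:KT}.
\end{remark}

Theorem \ref{thm:main} comes from a general principle, which passes from a profile decomposition in the diagonal norm to an inverse theorem at the endpoint. Let $H$ be a Hilbert space, $X$ a $\sigma$-finite measure space, and $U(t):H\to L^2(X)$ a strongly continuous family. Write $u=U(\cdot)f$, and let $E(t)$ be the section at time $t$ of $E\subset\R\times X$. For each $I\in\D$, suppose we are given a family of measurable subsets of $I\times X$, called \emph{boxes over $I$}. We fix an exponent $\sigma>1$ and assume:
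\begin{itemize}
\item[(A1)] $\|U(t)\|_{H\to L^2}\leq1$;
\item[(A2)] $\|U(t)U(s)^*\|_{L^1\to L^\infty}\leq C|t-s|^{-\sigma}$;
\item[(A3)] if $B$ is a box over $I'$, then $|B(t)|\leq C|I'|^\sigma$ and, for every $I\in\D$, the set $B\cap(I\times X)$ is covered by $C(|I|/|I'|+|I'|/|I|)^C$ boxes over $I$;
\item[(A4)] for every $\eta\in(0,1)$ there is an integer $K=K(\eta)\geq1$ such that, whenever $\|f\|_H\leq1$, there are a function $w$ and boxes $B_j$ over intervals $I_j$ with
\[
\|u-w\|_{L^{2+2/\sigma}_{t,x}}\leq\eta,\qquad |w|\leq K\sum_{j=1}^K|I_j|^{-\sigma/2}\mathbf 1_{B_j}.
\]
\end{itemize}
The first two assumptions are those of \cite{KT}, and (A4) is a weak form of the diagonal profile decomposition. Define
\[
\beta_I(f):=\sup_{B\text{ over }I}\frac1{|I|}\int_I\|u(t)\|_{L^2(B(t))}\,dt .
\]

\begin{thm}\label{thm:abs}
Assume (A1)--(A4) and let $r=2\sigma/(\sigma-1)$. For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $f\in H$,
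\[
C^{-1}\|\beta(f)\|_{\sparse}\leq\|u\|_{L^2_tL^r_x}\leq C_\varepsilon\|\beta(f)\|_{\sparse}+\varepsilon\|f\|_H.
\]
\end{thm}

If there is room for a Sobolev embedding, neither (A2) nor (A4) is needed. The next result, which is much easier, supplies the time exponent $2$ in the matrix-valued setting of \cite{FV}.

\begin{thm}\label{thm:gen}
Let $\mathcal L(\xi)$ be a measurable hermitian $N\times N$ symbol, homogeneous of degree $\alpha>0$ and bounded on the unit sphere. Assume that
\[
\|e^{it\mathcal L(D)}f\|_{L^2_tL^q_x}\leq C\|f\|_{\dot H^s},\qquad s=\tfrac d2-\tfrac dq-\tfrac\alpha2,
\]
for some $2<q<\infty$. Let $q<\tilde q<\infty$ and $\tilde s=s+d/q-d/\tilde q$. Then (i) and (ii) of Theorem \ref{thm:main} hold for $e^{it\mathcal L(D)}:\dot H^{\tilde s}\to L^2_tL^{\tilde q}_x$, with $\theta=1-q/\tilde q$. The packets with lifespan $I$ are now
\[
e^{-i\tau\mathcal L(D)}\Big[h^{\tilde s-\frac d2}\psi\Big(\frac{x-y}h\Big)v\Big],\qquad h=|I|^{1/\alpha},\quad\tau\in I,\quad y\in\R^d,
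\]
where $v$ is a unit vector of $\C^N$ and $\psi$ is a fixed Schwartz function.
\end{thm}

\begin{remark}
The proof of Lemma \ref{lem:sum} follows the Whitney decomposition of Keel and Tao; formulations in terms of weights appear in \cite{H,HT}. Covering a wave by tubes goes back to \cite{Bo}, and Tao \cite{T} constructs an exceptional set of tubes valid for all waves in a bilinear problem. The two lemmas of the appendix are standard. The new step is to remove boxes from the level sets of $u$ separately over every dyadic interval, so that what remains is small as an \emph{operator}. This kind of smallness survives the summation over all times and scales.
\end{remark}

\begin{remark}
We do not decide whether \eqref{eq:KT} has a maximizer. We also do not determine the best $\theta$ or the largest $p_0$ in Theorem \ref{thm:main}.
\end{remark}

We turn to some examples.

\begin{example}[Wave and Dirac propagators]\label{ex:wave}
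Let $d\geq4$ and $U(t)=e^{it|D|}\chi(D)$, where $\chi\in C_c^\infty(\R^d\setminus\{0\})$ and $|\chi|\le1$. Here $\sigma=(d-1)/2$ and $r=2(d-1)/(d-3)$. For $|I|\geq1$ the boxes are the planks
\[
t\in I,\qquad|\omega\cdot(x-y)-(t-t_I)|\leq1,\qquad|\pi_{\omega^\perp}(x-y)|\leq|I|^{1/2},
\]
with $|\omega|=1$. For $|I|<1$ they are the products of $I$ with balls of volume $|I|^\sigma$. Then (A1)--(A3) hold, and in Section \ref{sec:rest} we deduce (A4) from \cite{R}. So Theorem \ref{thm:abs} applies. Rescaling and summing the squares over dyadic frequencies gives the corresponding criterion for the endpoint estimate from $\dot H^{(d+1)/(2d-2)}$ to $L^2_t\dot B^0_{r,2}\subset L^2_tL^r_x$. The same holds for the massless Dirac equation, whose components solve the wave equation.
\end{example}

\begin{example}[Non-elliptic Schr\"odinger propagators]
For $L=\sum_{j\leq m}\partial_j^2-\sum_{j>m}\partial_j^2$, the estimate \eqref{eq:KT} holds by \cite{KT}. Theorem \ref{thm:gen} therefore applies to $e^{itL}$ for all $0<\tilde s<\frac d2-1$.
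\end{example}

Finally, let $V\in L^\infty_tL^{d/2,\infty}_x$. Global Strichartz estimates for $i\partial_t+\Delta-V$ hold if this norm is small, and may fail otherwise because of bound states. Our lemmas show that smallness is only needed on the tubes
\begin{equation}\label{eq:tube}
B=\{(t,x):t\in I,\ |x-y-2\xi(t-t_I)|\leq|I|^{1/2}\},\qquad I\in\D,\quad y,\xi\in\R^d.
\end{equation}

\begin{cor}\label{cor:pot}
For every $A>0$ there are $\varepsilon,C>0$ with the following property. Suppose that $\|V\|_{L^\infty_tL^{d/2,\infty}_x}\leq A$ and that $\iint_B|V|\leq\varepsilon|I|^{d/2}$ for all the tubes \eqref{eq:tube}. Then the problem $i\partial_tu+\Delta u=Vu$, $u(0)=f\in L^2$, has a unique Duhamel solution with $|V|^{1/2}u\in L^2_{t,x}$, and
\[
\|u\|_{L^\infty_tL^2_x}+\|u\|_{L^2_tL^{2d/(d-2)}_x}\leq C\|f\|_{L^2}.
\]
\end{cor}

We prove Theorem \ref{thm:abs} in Section \ref{sec:abs}, Theorem \ref{thm:main} in Section \ref{sec:main}, and the remaining statements in Section \ref{sec:rest}.

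\section{Proof of Theorem \ref{thm:abs}}\label{sec:abs}

Fix a large constant $C_0$, on which the implicit constants may depend. A measurable set $E\subset I\times X$ is \emph{adapted to $I$} if $|E(t)|\leq C_0|I|^\sigma$ for all $t$. For such a set define
\[
A_E:H\to L^2(I\times X),\qquad A_Ef=|I|^{-1/2}\mathbf 1_EU(\cdot)f.
\]
By (A1), $\|A_E\|\leq1$. By H\"older's inequality, for any function $v$,
\begin{equation}\label{eq:holder}
|I|^{-1/2}\|v\|_{L^2(E)}\leq\Big(\frac{|E|}{|I|^{\sigma+1}}\Big)^{\frac1{2\sigma+2}}\|v\|_{L^{2+2/\sigma}_{t,x}}.
\end{equation}

\begin{lem}\label{lem:sum}
Assume (A1), (A2). For each $I\in\D$, let $E_I$ be adapted to $I$ and let $M_I$ be a contraction of $L^2(I\times X)$. If $\|M_IA_{E_I}\|\leq\eta\leq1$ for all $I$, then
\[
\sum_{I\in\D}\|M_IA_{E_I}f\|^2_{L^2}\lesssim\eta^{1-\frac1\sigma}\|f\|_H^2.
\]
\end{lem}

\begin{proof}
We may assume that only finitely many $E_I$ are nonempty. Put
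\[
E_k=\bigcup_{I\in\D_k}E_I,\qquad T_k=\bigoplus_{I\in\D_k}A_{E_I}=2^{-k/2}\mathbf 1_{E_k}U(\cdot),\qquad\widetilde T_k=\bigoplus_{I\in\D_k}M_IA_{E_I}.
\]
By (A1), (A2) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:kernel}
\|\mathbf 1_{E_k(t)}U(t)U(s)^*\mathbf 1_{E_l(s)}\|_{L^2\to L^2}\lesssim\min\Big\{1,\Big(\frac{2^{(k+l)/2}}{|t-s|}\Big)^\sigma\Big\}.
\end{equation}
Hence $\|A_{E_I}A_{E_{I'}}^*\|\lesssim(1+|n|)^{-\sigma}$ if $I\in\D_k$ and $I'=I+2^kn$. Schur's test gives
\begin{equation}\label{eq:one}
\|T_k\|\lesssim1,\qquad\|\widetilde T_k\|^2\lesssim\sum_{n\in\Z}\min\{\eta^2,(1+|n|)^{-\sigma}\}\lesssim\eta^{2-\frac2\sigma}.
\end{equation}

To compare different scales, partition $\{t\neq s\}$, up to a null set, into squares $Q\times Q'$, where $Q,Q'\in\D_j$ are not adjacent but have adjacent parents. Each $Q$ has at most three partners, each at distance at least $2^j$. Let $a=k-j$ and $b=l-j$. By (A1) and \eqref{eq:one}, $\|\mathbf 1_QT_k\|\lesssim2^{-a_+/2}$. Combining this with \eqref{eq:kernel}, we obtain
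\begin{equation}\label{eq:block}
\|\mathbf 1_QT_kT_l^*\mathbf 1_{Q'}\|\lesssim\min\big\{2^{-(a_++b_+)/2},\,2^{(\sigma-1)(a+b)/2}\big\}\leq2^{-c(|a|+|b|)},
\end{equation}
with $c=\min\{1,\sigma-1\}/6$. For the last inequality, use the first term if $a_-+b_-\leq2(a_++b_+)$, and the second one otherwise.

For fixed $j$, the sum of the blocks obeys the same bound, by orthogonality. Summing over $j$ gives $\|T_kT_l^*\|\lesssim2^{-c|k-l|/2}$. Since the $M_I$ are contractions, $\widetilde T_k\widetilde T_l^*$ satisfies this estimate too. Its geometric mean with \eqref{eq:one} is
\[
\|\widetilde T_k\widetilde T_l^*\|\lesssim\eta^{1-\frac1\sigma}2^{-c|k-l|/4},
\]
and Schur's test concludes the proof.
\end{proof}

\begin{lem}\label{lem:remove}
Assume (A1), (A3), (A4). For every $\eta\in(0,1)$ there is $N=N(\eta)$ such that, for any $E$ adapted to $I$, some union $\Omega$ of at most $N$ boxes over $I$ satisfies $\|A_{E\setminus\Omega}\|\leq\eta$. One can take $N\lesssim(K(c\eta)/\eta)^C$.
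\end{lem}

\begin{proof}
Suppose that $\|A_Ef\|_{L^2}>\eta$ for a unit vector $f$. Apply (A4) with $c\eta$ in place of $\eta$, and write $K=K(c\eta)$. If $c$ is small, \eqref{eq:holder} gives $|I|^{-1/2}\|w\|_{L^2(E)}\geq\eta/2$. So there is a box $B$, over some interval $I'$, with
\[
|E\cap B|\geq\kappa|I||I'|^\sigma,\qquad\kappa:=\frac{\eta^2}{4K^4}.
\]
Since $|E|\lesssim|I|^{\sigma+1}$ and $|B|\lesssim|I'|^{\sigma+1}$, this forces
\[
\kappa\lesssim|I'|/|I|\lesssim\kappa^{-1/\sigma}.
\]
Consequently $|E\cap B|\gtrsim\kappa^{\sigma+1}|I|^{\sigma+1}$ and, by (A3), $E\cap B$ is covered by $O(\kappa^{-C})$ boxes over $I$. Remove these boxes from $E$, and repeat as long as the operator norm exceeds $\eta$. As $|E|\lesssim|I|^{\sigma+1}$, the procedure stops after $O(\kappa^{-\sigma-1})$ steps.
\end{proof}

We apply these lemmas to the level sets of $u=U(\cdot)f$. For $k\in\Z$, let $\lambda_k(t)$ be the value at $2^{k\sigma}$ of the decreasing rearrangement of $|u(t)|$, and put
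\[
E_k=\{(t,x):|u(t,x)|>\lambda_k(t)\},\qquad m(t,k)=\|u(t)\|_{L^2(E_k(t))}.
\]
For $I\in\D_k$, the set $E_I=E_k\cap(I\times X)$ is adapted to $I$. Let $\mu$ be the measure on $\R\times\Z$ given by $\int g\,d\mu=\sum_k2^{-k}\int g(t,k)\,dt$. Lemma \ref{lem:sum} with $\eta=1$ says that
\begin{equation}\label{eq:m2}
\|m\|_{L^2(\mu)}\lesssim\|f\|_H.
\end{equation}

The function $m$ controls the Lebesgue norms of $u$. Indeed, if $E_{k+1}(t)\setminus E_k(t)$ is nonempty, then $\lambda_k(t)>\lambda_{k+1}(t)$. The set $\{|u(t)|\geq\lambda_k(t)\}$ then lies in $E_{k+1}(t)$ and has measure at least $2^{k\sigma}$. Thus
\[
|u(t,x)|\leq\lambda_k(t)\leq2^{-k\sigma/2}m(t,k+1)\quad\text{on }E_{k+1}(t)\setminus E_k(t).
\]
These sets partition $\{u(t)\neq0\}$ up to a null set. So, for $2<q<\infty$,
\begin{equation}\label{eq:Lq}
\|u(t)\|_{L^q}\lesssim\|2^{-k/p}m(t,k)\|_{\ell^q_k},\qquad\frac1p=\sigma\Big(\frac12-\frac1q\Big).
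\end{equation}
The heart of the proof is the following pointwise bound.

\begin{prop}\label{prop:key}
Assume (A1)--(A4). For every $\delta\in(0,1]$ there is $\Lambda=\Lambda(\delta)$ such that, for every $f\in H$, some function $e\geq0$ satisfies
\begin{equation}\label{eq:key}
m(t,k)\leq\Lambda\beta_I(f)+e(t,k)\quad(t\in I\in\D_k),\qquad\|e\|_{L^2(\mu)}\leq\delta\|f\|_H.
\end{equation}
If $K(\eta)\lesssim\eta^{-C}$, one can take $\Lambda\lesssim\delta^{-C'}$.
\end{prop}

\begin{proof}
Let $\eta<1/2$. For each $I$, Lemma \ref{lem:remove} provides at most $N(\eta)$ boxes $B_{I,i}$, with union $\Omega_I$, such that $\|A_{E_I\setminus\Omega_I}\|\leq\eta$. By Chebyshev's inequality, the set
\[
Z_I=\Big\{t\in I:\sum_i\|u(t)\|_{L^2(B_{I,i}(t))}>N\eta^{-2}\beta_I(f)\Big\}
\]
has measure at most $\eta^2|I|$. Define
\[
E_I'=(E_I\setminus\Omega_I)\cup\big(E_I\cap(Z_I\times X)\big),\qquad e(t,k)=\|u(t)\|_{L^2(E'_I(t))}.
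\]
The pointwise bound in \eqref{eq:key} then holds with $\Lambda=N\eta^{-2}$. By (A1), $\|A_{E_I'}\|\leq2\eta$, so Lemma \ref{lem:sum} gives
\[
\|e\|_{L^2(\mu)}^2=\sum_I\|A_{E_I'}f\|_{L^2}^2\lesssim\eta^{1-\frac1\sigma}\|f\|_H^2.
\]
It remains to choose $\eta=c\,\delta^{2\sigma/(\sigma-1)}$.
\end{proof}

We can now prove Theorem \ref{thm:abs}. Put $\M a(t)=\sup_{I\ni t}|I|^{-1/2}a_I$, so that $\|\M a\|_{L^2}\sim\|a\|_{\sparse}$ by Lemma \ref{lem:sparse}. Proposition \ref{prop:key} gives
\[
\big\|\sup_k2^{-k/2}m(t,k)\big\|_{L^2_t}\lesssim\Lambda\|\beta(f)\|_{\sparse}+\delta\|f\|_H.
\]
Use \eqref{eq:Lq} with $(p,q)=(2,r)$, interpolate $\ell^r$ between $\ell^2$ and $\ell^\infty$, and recall \eqref{eq:m2}. Since $1-2/r=1/\sigma$, we get
\begin{equation}\label{eq:final}
\|u\|_{L^2_tL^r_x}\lesssim\big(\Lambda\|\beta(f)\|_{\sparse}+\delta\|f\|_H\big)^{\frac1\sigma}\|f\|_H^{1-\frac1\sigma}.
\end{equation}
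The upper bound follows by taking $\delta$ small and using Young's inequality.

Conversely, H\"older's inequality gives $\|u(t)\|_{L^2(B(t))}\lesssim|I|^{1/2}\|u(t)\|_{L^r}$ for a box $B$ over $I$. So $\M\beta(f)$ is dominated by the Hardy--Littlewood maximal function of $t\mapsto\|u(t)\|_{L^r}$, which proves the lower bound. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Here $U(t)=e^{it\Delta}$, $\sigma=d/2$, and the boxes are the tubes \eqref{eq:tube}. Assumptions (A1)--(A3) hold, the coverings in (A3) being made of parallel tubes. We must verify (A4) with polynomial bounds, and then replace $\beta_I$ by $\gamma_I$.

We first note that, for a fixed continuous seminorm $[\,\cdot\,]$ on the Schwartz space,
\begin{equation}\label{eq:gabor}
\Big|\Big\langle u(t),|I|^{-\frac d4}e^{i\xi\cdot x}\chi\Big(\frac{x-y}{|I|^{1/2}}\Big)\Big\rangle\Big|\leq[\chi]\,\gamma_I(f),\qquad t\in I,\quad y,\xi\in\R^d.
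\end{equation}
Indeed, by the symmetries we may take $I=[0,1)$ and $y=\xi=0$. Then $g=e^{-it\Delta}\chi$ is a Schwartz function, uniformly for $t\in I$. In the inversion formula
\[
g=(2\pi)^{-d}\iint\langle g,\varphi_{I,y,\xi}\rangle\varphi_{I,y,\xi}\,dy\,d\xi,
\]
the $L^1$ norm of the coefficients is bounded by a Schwartz seminorm of $g$. This proves \eqref{eq:gabor}.

\begin{lem}
Assumption (A4) holds with $K(\eta)\lesssim\eta^{-C}$.
\end{lem}

\begin{proof}
Let $q=2+4/d$ and $q_0=2(d^2+3d+1)/d^2>q$. The refined Strichartz inequality of Killip and Visan \cite[Section 4.4]{KV} states that
\[
\|u\|_{L^q_{t,x}}\lesssim\|f\|_{L^2}^{\frac{d+1}{d+2}}\Big(\sup_Q|Q|^{\frac{d+2}{dq_0}-\frac12}\|e^{it\Delta}f_Q\|_{L^{q_0}_{t,x}}\Big)^{\frac1{d+2}},
\]
where $Q$ ranges over dyadic cubes and $\widehat{f_Q}=\mathbf 1_Q\widehat f$. Suppose that $\|f\|_{L^2}\leq1$ and $\|u\|_{L^q_{t,x}}\geq\eta/2$. Interpolating $L^{q_0}$ between $L^q$ and $L^\infty$, we find $Q,t,y$ with
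\[
|Q|^{-1/2}|e^{it\Delta}f_Q(y)|\gtrsim\eta^C.
\]
Up to a constant, this is the pairing in \eqref{eq:gabor} with $|I|=|Q|^{-2/d}$ and $\widehat\chi=\mathbf 1_{[0,1]^d}$. Smoothing this indicator at a scale $c\eta^{C'}$ changes the pairing by less than half of the lower bound, and makes $[\chi]$ polynomial in $1/\eta$. Hence $\sup_I\gamma_I(f)\gtrsim\eta^{C''}$.

Subtract from $f$ its orthogonal projection on a packet with such a correlation, and repeat. Each step lowers the squared norm by at least $c\eta^{2C''}$. After $n\lesssim\eta^{-2C''}$ steps we have
\[
f=\sum_{j=1}^nc_j\varphi_j+R,\qquad|c_j|\leq1,\qquad\|e^{it\Delta}R\|_{L^q_{t,x}}\leq\eta/2,
\]
where the $\varphi_j$ are packets.

The evolution of $\varphi_{[0,1),0,0}$ is bounded by $1$, and its $L^q_{t,x}$ norm outside $\{|t|\leq L,\ |x|\leq L^2\}$ is $O(L^{-1/q})$. This region is covered by $O(L^{2d+1})$ boxes over unit intervals. Take $L=C(1+n/\eta)^q$ and transport this covering to each $\varphi_j$ by the symmetries.
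\end{proof}

\begin{lem}\label{lem:gauss}
For every $n\geq1$ there are $e_I\geq0$ such that
\[
\beta_I(f)\lesssim n^C\gamma_I(f)+e_I,\qquad\sum_Ie_I^2\lesssim n^{-c}\|f\|_{L^2}^2.
\]
\end{lem}

\begin{proof}
For each $I$ choose a tube $B$, with parameter $\xi$, on which the average defining $\beta_I(f)$ is at least $\beta_I(f)/2$. Let $B^*$ be the concentric tube of twice the radius. Fix a smooth $\rho\geq0$, supported in the unit ball, with $\int\rho=1$. Let $P$ be the convolution in $x$ with
\[
e^{i\xi\cdot x}\big(n|I|^{-1/2}\big)^d\rho\big(n|I|^{-1/2}x\big).
\]
By \eqref{eq:gabor}, $|Pu|\lesssim n^C|I|^{-d/4}\gamma_I(f)$ on $I\times\R^d$.

On $B$ we have $(1-P)u=(1-P)(\mathbf 1_{B^*}u)$. The operator $M_I=\frac12\mathbf 1_B(1-P)$ is a contraction, and the first claim follows with $e_I=\|M_IA_{B^*}f\|_{L^2}$.

To estimate the norm of $M_IA_{B^*}$, we may assume that $I=[0,1)$ and $y=\xi=0$. The local smoothing estimate \cite{CS} gives, for every $g\in L^2$,
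\[
\|e^{it\Delta}(1-P)g\|_{L^2([0,1]\times\{|x|\leq1\})}\lesssim\|(1-P)g\|_{H^{-1/2}}\lesssim n^{-1/2}\|g\|_{L^2}.
\]
So $\|M_IA_{B^*}\|\lesssim n^{-1/2}$, and the second claim follows from Lemma \ref{lem:sum}.
\end{proof}

Combine Proposition \ref{prop:key} with Lemma \ref{lem:gauss}, taking for $n$ a large power of $2/\delta$. We obtain constants $A,C_1>0$ such that, for every $\delta\in(0,1]$, some $e\geq0$ satisfies
\begin{equation}\label{eq:keyG}
m(t,k)\leq C_1\delta^{-A}\gamma_I(f)+e(t,k)\quad(t\in I\in\D_k),\qquad\|e\|_{L^2(\mu)}\leq\delta\|f\|_{L^2}.
\end{equation}

\emph{Proof of (i) and (ii).} For $t\in I$ we have $\|e^{it\Delta}\varphi_{I,y,\xi}\|_{L^{r'}}\lesssim|I|^{1/2}$. Hence $\M\gamma(f)(t)\lesssim\|u(t)\|_{L^r}$, which is the lower bound in \eqref{eq:two}. By \eqref{eq:KT}, it also gives $\|\gamma(f)\|_{\sparse}\lesssim\|f\|_{L^2}$.

Starting from \eqref{eq:keyG}, the proof of \eqref{eq:final} yields
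\[
\|u\|_{L^2_tL^r_x}\lesssim\big(\delta^{-A}\|\gamma(f)\|_{\sparse}+\delta\|f\|_{L^2}\big)^{\frac2d}\|f\|_{L^2}^{1-\frac2d}.
\]
The choice $\delta^{A+1}=c\|\gamma(f)\|_{\sparse}/\|f\|_{L^2}$ proves the upper bound, with $\theta=2/(d(A+1))$. Part (ii) follows from (i) and Lemma \ref{lem:greedy}.

\emph{Proof of (iii).} Let $\|f\|_{L^2}=1$ and $\gamma=\sup_I\gamma_I(f)$. For $j\geq0$ put $b_j=2C_12^{Aj}\gamma$, and use \eqref{eq:keyG} with $\delta=2^{-j}$. Where $m>b_j$ we have $m\leq2e$, so
\[
\int_{\{m>b_j\}}m^2\,d\mu\leq4^{1-j}.
\]
Together with \eqref{eq:m2}, this gives
\[
\int m^p\,d\mu\lesssim b_0^{p-2}+\sum_{j\geq0}b_{j+1}^{p-2}\,4^{-j}\lesssim\gamma^{p-2},\qquad2<p\leq2+\frac1A.
\]
If also $p\leq2+4/d$, then $p\leq q$, and \eqref{eq:Lq} gives $\|u\|^p_{L^p_tL^q_x}\lesssim\int m^p\,d\mu$. This proves \eqref{eq:sharp} with $p_0=2+\min\{1/A,4/d\}$. The optimality was shown in Remark \ref{rem:fail}. \qed

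\section{Proof of the remaining statements}\label{sec:rest}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Choose a real radial $\chi\in C_c^\infty(\R^d\setminus\{0\})$ with $\sum_k\chi(2^{k/\alpha}\xi)=1$ for $\xi\neq0$, and set $\widehat\psi=|\xi|^{-2\tilde s}\chi$. Write $u=e^{it\mathcal L(D)}f$. Computing the $\dot H^{\tilde s}$ pairing, and using $\frac d2-\tilde s=\frac d{\tilde q}+\frac\alpha2$, we find
\begin{equation}\label{eq:gam}
|I|^{-1/2}\gamma_I(f)=c\sup_{\tau\in I}h^{d/\tilde q}\|\chi(hD)u(\tau)\|_{L^\infty},\qquad h=|I|^{1/\alpha}.
\end{equation}
The refined Sobolev inequality \cite{GMO} states that
\[
\|g\|_{L^{\tilde q}}\lesssim\big\||D|^{\tilde s-s}g\big\|_{L^q}^{q/\tilde q}\,\|g\|_{\dot B^{-d/\tilde q}_{\infty,\infty}}^{1-q/\tilde q}.
\]
For $g=u(t)$, the Besov norm is $O(\M\gamma(f)(t))$, by \eqref{eq:gam}. The upper bound follows from H\"older's inequality in time, the hypothesis applied to $|D|^{\tilde s-s}f$, and Lemma \ref{lem:sparse}.

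Conversely, the time frequencies of $\chi(hD)u$ are $O(|I|^{-1})$. So this function is reproduced by convolution in time with a Schwartz bump of width $|I|$. By Bernstein's inequality in $x$, the right side of \eqref{eq:gam} is then dominated, at every point of $I$, by the maximal function of $\|u(\cdot)\|_{L^{\tilde q}}$. This is the lower bound.

Finally, $\|u\|_{L^2_tL^{\tilde q}_x}\lesssim\|f\|_{\dot H^{\tilde s}}$ by Sobolev embedding, so Lemma \ref{lem:greedy} gives the decomposition.
\end{proof}

\begin{proof}[Verification of (A4) in Example \ref{ex:wave}]
Let $q=2(d+1)/(d-1)=2+2/\sigma$. If (A4) fails for some $\eta$, there are $f_n$ in the unit ball of $L^2$ for which it fails with $K=n$. The waves $u_n=U(\cdot)f_n$ have data bounded in $\dot H^{1/2}\times\dot H^{-1/2}$. Fix a small $c>0$. By the profile decomposition of Ramos \cite{R}, along a subsequence and for some $J$,
\[
\limsup_{n\to\infty}\Big\|u_n-\sum_{j=1}^J\Gamma_n^jv^j\Big\|_{L^q_{t,x}}<c\eta.
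\]
Here the $\Gamma^j_n$ are isometries of $L^q_{t,x}$ induced by translations, dilations and Lorentz transformations. By density we may take $v^j\in C_c^\infty(\R^{1+d})$.

Choose a Schwartz function $\kappa$ on $\R^{1+d}$ with mean zero and $\kappa*u_n=u_n$ for all $n$. It is enough to examine each $\kappa*\Gamma_n^jv^j$. The function $\Gamma_n^jv^j$ is an $L^q$-normalized bump on a plank of thickness $h_n$, length $\tau_n\geq h_n$ and widths $(h_n\tau_n)^{1/2}$. After passing to a subsequence there are three cases.

If $h_n\to\infty$, then $\|\kappa*\Gamma_n^jv^j\|_{L^q}\lesssim h_n^{-1}$, because $\kappa$ has mean zero. If $h_n\to0$, the same norm is $O(h_n^{1-1/q})$ by H\"older's inequality, since the bump lies in a slab of thickness $O(h_n)$. If $h_n\sim1$, the convolution is $O(\tau_n^{-\sigma/2})$ and decays rapidly away from the plank. Up to an error $c\eta/J$ in $L^q$, it is then supported in a bounded number of boxes over intervals of length comparable to $\tau_n$.

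So (A4) holds for $f_n$, for large $n$, with a constant independent of $n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pot}]
Let $W=|V|^{1/2}$ and $E_k=\{2^{-k}<|V|\leq2^{1-k}\}$. For $I\in\D_k$, the set $E_I=E_k\cap(I\times\R^d)$ is adapted to $I$, with $C_0$ depending on $A$. Moreover $|E_I\cap B|\leq\varepsilon|I|^{\sigma+1}$ for every tube $B$ over $I$. Given $\eta$, Lemma \ref{lem:remove}, \eqref{eq:holder} and the diagonal Strichartz inequality show that
\[
\|A_{E_I}\|\leq\eta+C(N(\eta)\varepsilon)^{\frac1{d+2}}\leq2\eta
\]
if $\varepsilon$ is small. By \eqref{eq:one} with $M_I=1$, we get $\|T_k\|^2\lesssim\eta^{2-2/\sigma}$. Hence each block in \eqref{eq:block} has norm $O(\eta^{1-1/\sigma}2^{-c(|a|+|b|)/2})$.

Now sum only the blocks with $0<s<t$, or only those with $t<s<0$. The sets $E_k$ are disjoint and $W\sim2^{-k/2}$ on $E_k$. So Schur's test shows that
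\[
F\mapsto W(t)\int_0^te^{i(t-s)\Delta}W(s)F(s)\,ds
\]
has norm $O(\eta^{1-1/\sigma})$ on $L^2_{t,x}$. For small $\eta$, the Duhamel equation for $Wu$ is uniquely solved by a Neumann series, and $\|Wu\|_{L^2_{t,x}}\lesssim\|We^{it\Delta}f\|_{L^2_{t,x}}\lesssim\|f\|_{L^2}$ by Lemma \ref{lem:sum}.

It follows that $\|Vu\|_{L^2_tL^{r',2}_x}\lesssim\|f\|_{L^2}$. Since the Duhamel operator maps $L^2_tL^{r',2}_x$ into $L^\infty_tL^2_x\cap L^2_tL^r_x$ by \cite{KT}, the proof is complete.
\end{proof}

\appendix
\section{}

We prove here the two elementary facts used above. The first is a standard stopping-time argument. Recall that $\M a(t)=\sup_{I\ni t}|I|^{-1/2}a_I$.

\begin{lem}\label{lem:sparse}
We have $\frac12\|a\|_{\sparse}^2\leq\|\M a\|_{L^2}^2\leq8\|a\|_{\sparse}^2$.
\end{lem}

\begin{proof}
For a sparse family, $\sum a_I^2\leq2\sum\int_{G_I}(\M a)^2$, which gives the first inequality.

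For the second we may assume that $a$ is finitely supported. The set $\Omega_j=\{\M a>2^j\}$ is the disjoint union of the maximal intervals with $a_I^2>4^j|I|$. Call such an interval \emph{$j$-good} if $|I\cap\Omega_{j+1}|\leq|I|/2$. An interval is $j$-good for at most one $j$, and the sets $G_I=I\setminus\Omega_{j+1}$ show that the good intervals form a sparse family. The other maximal intervals have total length at most $2|\Omega_{j+1}|$. Therefore
\[
\sum_j4^j|\Omega_j|\leq\sum_{I\text{ good}}a_I^2+\frac12\sum_j4^j|\Omega_j|.
\]
The sums are finite, and $\|\M a\|_{L^2}^2\leq4\sum_j4^j|\Omega_j|$. The claim follows.
\end{proof}

The second is a form of the matching pursuit algorithm \cite{MZ}.

\begin{lem}\label{lem:greedy}
For each $I\in\D$ let $\Phi_I$ be a set of vectors (packets) in a Hilbert space, and let $\gamma_I(f)=\sup_{\varphi\in\Phi_I}|\langle f,\varphi\rangle|$. Suppose that $\|\gamma(f)\|_{\sparse}\leq B\|f\|$ for all $f$. Then, for every $f$ and $J\geq1$, there are trains $W^j=\sum_Ic_I^j\varphi_I^j$ such that $R=f-\sum_{j=1}^JW^j$ satisfies
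\[
\|\gamma(R)\|_{\sparse}\leq2BJ^{-1/2}\|f\|,\qquad B^2\sum_{j,I}|c_I^j|^2+\|R\|^2\leq\|f\|^2.
\]
\end{lem}

\begin{proof}
By duality, every train satisfies $\|\sum c_I\varphi_I\|\leq B\|c\|_{\ell^2}$. Put $R^0=f$. Given $R^j$, choose a finite sparse family and packets $\varphi_I$ with
\[
s_j^2:=\sum_I|\langle R^j,\varphi_I\rangle|^2\geq\tfrac14\|\gamma(R^j)\|_{\sparse}^2.
\]
Set $c_I^{j+1}=B^{-2}\langle R^j,\varphi_I\rangle$, $W^{j+1}=\sum_Ic_I^{j+1}\varphi_I$ and $R^{j+1}=R^j-W^{j+1}$. Expanding the square gives
\[
\|R^{j+1}\|^2\leq\|R^j\|^2-B^{-2}s_j^2=\|R^j\|^2-B^2\sum_I|c_I^{j+1}|^2.
\]
Hence $s_j^2\leq B^2\|f\|^2/J$ for some $j<J$. Take $R=R^j$, and replace the later trains by zero.
\end{proof}

\end{document}
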